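# The Dirichlet mixture posterior for a monotone density: sharp local rates, a Bernstein–von Mises theorem, and vanishing coverage

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local behaviour of the posterior under the Dirichlet process mixture of uniforms, the standard prior for a decreasing density. For Lipschitz densities it contracts at rate $(\log n/n)^{1/3}$, pointwise and in supremum norm, including at the origin. The best exponent previously known was $2/9$. At a point where the density has negative slope, the posterior is asymptotically Gaussian, but its centre misses the truth by $\sqrt{\log n}\,U$ standard deviations, with $U$ asymptotically uniform on $[-1,1]$. The logarithm in the rate therefore cannot be removed, and the 95% credible interval has frequentist coverage asymptotic to $\Phi^{-1}(0.975)/\sqrt{\log n}$. An explicit inflation restores nominal coverage.

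## 1. Introduction and results

Let $X=(X_1,\dots,X_n)$ be an i.i.d. sample from a nonincreasing density $f_0$ on $[0,\infty)$, with distribution $F_0$. We consider the prior [2, 14]
$$f(y)=\int_{[y,\infty)}\theta^{-1}G(d\theta),\qquad G\sim \mathrm{DP}(\alpha),$$
where $\alpha(d\theta)=a(\theta)\,d\theta$ is a measure on $(0,\infty)$ of finite total mass $A$. We assume that $\alpha(y,\infty)>0$ whenever $F_0(y)<1$, so that the posterior $\Pi(\cdot\mid X)$ is defined. Values at $0$ are right limits. From now on $f$ is a posterior draw, and $P$ is the joint law of the data and all draws.

### Previous results

Salomond [14] proved posterior contraction in $L^1$ at rate $(\log n/n)^{1/3}$ for bounded, compactly supported $f_0$. At interior points he obtained only $(\log n/n)^{2/9}$, which reflects a limitation of the testing method [7]. He left open whether the pointwise rate is $n^{-1/3}$ up to logarithms, remarking that this would require control close to a Bernstein–von Mises theorem. He also expected inconsistency at $0$ when $a$ vanishes only polynomially there.

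Jongbloed, van der Meulen and Pang [8] pointed out a gap in the treatment of the origin in [14]. They obtained the rate $n^{-2/9}$, up to logarithms, on a set of densities with controlled increments near $0$. Their simulations suggested $n^{-1/3}$. Martin [10] observed in simulations that the pointwise credible intervals undercover.

Sharper results are known for other procedures. Chakraborty and Ghosal [4] project an unconstrained histogram posterior onto the monotone densities, and obtain the optimal rate and a limiting coverage above the nominal level. Castillo [3] proves optimal supremum-norm rates for log-density and dyadic histogram priors. Reiß and Schmidt-Hieber [13] study step-function priors in a support-boundary model, and prove both Bernstein–von Mises theorems and loss of coverage for an integral functional. To our knowledge, the local rate, limit law and coverage of the Dirichlet mixture posterior have remained unknown.

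### New results

The first result needs no smoothness, boundedness or tail assumption on $f_0$.

**Theorem 1.** There is a constant $C$, depending only on $A$, with the following property. Let $n\ge2$ and $0\le u<v$. Let $J$ be the middle third of $[u,v]$, assume $\alpha(J)>0$, and put
$$\delta^2=\frac{\log(nA/\alpha(J))}{n(v-u)}.$$
With probability at least $1-Cn^{-3}$,
$$\sqrt{f(v)}\le\sqrt{f_0(u)}+C\delta,\qquad \sqrt{f(u)}\ge\sqrt{f_0(v)}-C\delta .$$

**Theorem 2.** Let $a$ be bounded, let $s,c,p>0$, and put $\varepsilon_n=(\log n/n)^{s/(2s+1)}$.

(a) Let $x\ge0$. Suppose that $|f_0(y)-f_0(x)|=O(|y-x|^s)$ and $a(y)\ge cy^p$ for $y$ near $x$. Then $P(|f(x)-f_0(x)|>C\varepsilon_n)\to0$ for some $C$.

(b) Suppose that $f_0$ is Hölder of order $s\le1$ on $[0,\infty)$, and that $a(y)\ge c\min\{y,f_0(y)\}^p$ for all $y$. Then $P(\sup_{y\ge0}|f(y)-f_0(y)|>C\varepsilon_n)\to0$ for some $C$.

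Since $f_0(y)\le1/y$, a half-Cauchy density $a$ satisfies the conditions on the prior for every $f_0$. The case $s=1$ answers the rate question of [14, 8] and disproves the expected inconsistency at $0$.

For the main theorem, fix $x>0$ and assume:

**(S)** $f_0(x)>0$, $f_0'(x)<0$, $a(x)>0$, and for some $\eta\in(0,1]$, as $t\to0$,
$$f_0(x+t)=f_0(x)+f_0'(x)t+O(|t|^{1+\eta}),\qquad a(x+t)=a(x)+O(|t|^\eta).$$

Put
$$h_n=\Big(\frac{4f_0(x)\log n}{nf_0'(x)^2}\Big)^{1/3},\qquad \sigma_n^2=\frac{f_0(x)}{nh_n}.$$
Let $m_n$ be the posterior median of $f(x)$. For $\gamma\in(0,1)$, let $\mathcal I_n$ be the equal-tailed credible interval of level $1-\gamma$, and let $z_\gamma=\Phi^{-1}(1-\gamma/2)$.

**Theorem 3.** Assume (S).

(a) *Bernstein–von Mises.* In probability,
$$\sup_z\big|\Pi(f(x)\le m_n+\sigma_nz\mid X)-\Phi(z)\big|\to0.$$

(b) *Limit law.* We have $(m_n-f_0(x))/(\sigma_n\sqrt{\log n})\Rightarrow\mathrm{Unif}[-1,1]$. Equivalently,
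$$\Big(\frac n{\log n}\Big)^{1/3}(m_n-f_0(x))\Rightarrow|4f_0(x)f_0'(x)|^{1/3}\,\mathrm{Unif}[-\tfrac12,\tfrac12].$$
The same holds with $m_n$ replaced by the posterior mean or by a posterior draw.

(c) *Coverage.*
$$P(f_0(x)\in\mathcal I_n)=(1+o(1))\frac{z_\gamma}{\sqrt{\log n}}.$$

(d) *Recalibration.* The interval $m_n\pm(1-\gamma)\sqrt{\log n}\,|\mathcal I_n|/(2z_\gamma)$ has coverage tending to $1-\gamma$.

For comparison, the Grenander estimator has the same constant $|4f_0f_0'|^{1/3}$, but rate $n^{-1/3}$ and Chernoff's limit law [12]. The large parameter in our proof is $\log n$, so (c) should not be read as a numerical prediction at moderate sample sizes.

**Corollary 4.** Assume the hypotheses of Theorem 2(b) with $s=1$, and assume (S) at almost every $x\in[0,B]$, where $B<\infty$. Then, in probability,
$$\Big(\frac n{\log n}\Big)^{1/3}\int_0^B|f-f_0|\to\frac14\int_0^B|4f_0f_0'|^{1/3}.$$

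The example $f_0(y)=2(1-y)$, $a(y)=2y$ on $[0,1]$ shows that the logarithm in the $L^1$ theorem of [14] is necessary.

### Method

Each jump of $f$ costs about $\frac13\log n$ in log prior weight. This forces posterior draws to be nearly regular staircases with steps of width $h_n$ (Section 5). Gaussian integration by parts, used as in spin glass theory [15], then shows that the data pin down the positions of the steps (Section 6). The posterior spread therefore does not reflect the sawtooth-shaped error of the staircase. These facts give Theorem 3 at a random point near $x$ (Section 7).

We pass to the fixed point $x$ by a slow deformation in two opposite directions (Section 8). This device comes from proofs of the Mermin–Wagner theorem [11, 6]; see [1] for disordered systems. Here the deformation acts on the noise as well as on the path.

Besides Bernstein's inequality, we use the following standard results.

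* **Strong approximation [9].** The empirical distribution function $\mathbb F_m$ of $m$ uniform variables can be coupled with a Brownian bridge $\mathbb B$ so that $\sup_t|m(\mathbb F_m(t)-t)-\sqrt m\,\mathbb B(t)|\le C\log m+z$ with probability at least $1-Ce^{-cz}$.
* **Entropy [16, Theorem 2.7.5].** The monotone functions $[0,1]\to[0,1]$ have $L^2$ covering number at most $e^{C/s}$ at radius $s$.
* **Gaussian suprema [16, Corollary 2.2.8 and Proposition A.2.1].** We use Dudley's entropy bound, and the fact that the supremum of a centred Gaussian process with variances at most $\sigma^2$ exceeds its mean by $z$ with probability at most $2e^{-z^2/2\sigma^2}$.

Constants $c,C>0$ may change from line to line.

## 2. Proof of Theorem 1

Let $\xi$ be a gamma random measure with shape $\alpha$ and rate $n$. Its total mass $T$ is independent of $G=\xi/T\sim\mathrm{DP}(\alpha)$ [5]. Put
$$\nu(d\theta)=\theta^{-1}\xi(d\theta),\qquad\lambda(y)=\nu[y,\infty)=Tf(y).$$
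The locations and sizes of the atoms of $\nu$ form a Poisson process with intensity
$$a(\theta)s^{-1}e^{-n\theta s}\,d\theta\,ds.\tag{1}$$

Reweight this law by $\prod_i\lambda(X_i)=T^n\prod_if(X_i)$, and call the result the posterior of $\nu$. Under it, $f$ has law $\Pi(\cdot\mid X)$ and $T\sim\mathrm{Gamma}(n+A,n)$. Thus
$$P\big(|T-1|>C\sqrt{\log n/n}\big)\le n^{-3}.\tag{2}$$
Write $\mathcal L(\nu)=\sum_i\log\lambda(X_i)-n\int\lambda$, and let $\mathcal N=\sum_i\delta_{X_i}$.

**Lemma 5.** Fix the data, numbers $\Delta,z>0$, and disjoint intervals $I,J$ bounded away from $0$, with $\alpha(J)>0$. Define
$$\nu_s=\nu+s\,\frac{\nu|_J}{\nu(J)}-s\,\frac{\nu|_I}{\nu(I)}.$$
Consider the event that $\nu(I)\ge2\Delta$ and $\mathcal L(\nu_s)\ge\mathcal L(\nu)+z$ for all $s\in[\Delta/2,\Delta]$. Its posterior probability is at most $Ce^{-z}/\alpha(J)$, where $C$ depends only on $A$. The same holds for $I=\emptyset$, with the term and the condition involving $I$ omitted.

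*Proof.* For nonempty $I$ we may assume $\alpha(I)>0$. Condition on $\nu$ outside $I\cup J$, on its normalized restrictions to $I$ and $J$, and on $S=\nu(I)+\nu(J)$. The mass and the normalized shape of a gamma measure are independent. Hence $q=\nu(J)$ has conditional density proportional to
$$q^{\alpha(J)-1}(S-q)^{\alpha(I)-1}e^{\mathcal L}.$$

Let $K_j=[j\Delta/4,(j+1)\Delta/4)$, and suppose the event occurs at some $q\in K_j$. Then $\mathcal L$ is larger by at least $z$ everywhere on $K_{j+3}$. Moreover $S-q$ varies by a factor of at most $2$ on $K_j\cup\dots\cup K_{j+3}$, and
$$\int_{K_j}q^{\alpha(J)-1}dq\le4\max\{1,1/\alpha(J)\}\int_{K_{j+3}}q^{\alpha(J)-1}dq.$$
So the part of the event in $K_j$ has probability at most $Ce^{-z}/\alpha(J)$ times the probability of $K_{j+3}$. Sum over $j$. If $I=\emptyset$, do not condition on $S$ and omit the factor involving it. ∎

Put $L=\log(nA/\alpha(J))$. Apply Bernstein's inequality to the intervals whose endpoints are $i/n$-quantiles of $F_0$, and sandwich arbitrary intervals between these. With probability at least $1-n^{-3}$,
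$$|\sqrt{\mathcal N(K)}-\sqrt{nF_0(K)}|\le C\sqrt{\log n}\quad\text{for all intervals }K.$$
Fix such data. For bounded intervals with $|K|\ge(v-u)/3$ we get
$$\sqrt{\frac{\mathcal N(K)}{n|K|}}\ \begin{cases}\le\sqrt{f_0(u)}+C_0\delta,&K\subset[u,\infty),\\ \ge\sqrt{f_0(v)}-C_0\delta,&K\subset[0,v].\end{cases}\tag{3}$$

*Upper bound.* Let $m=\sqrt{f_0(u)}+C_0\delta$ and $\Delta=5\delta(m+5\delta)$. Suppose that $\lambda(v)\ge(m+10\delta)^2=m^2+4\Delta$. Let $w$ be the first observation beyond $v$ with $\lambda(w)<m^2+2\Delta$, or $w=\infty$ if there is none. Then $I=[v,w)$ has $\nu(I)\ge2\Delta$.

Passing to $\nu_s$ replaces $\lambda$ by $\lambda-sb$. Here $b$ is unimodal with values in $[0,1]$, vanishes off $[u,w)$, and equals $1$ on the last third of $[u,v]$. Applying (3) to the level sets of $b$ gives $\sum_ib(X_i)\le m^2n\int b$.

At observations with $b>0$ we have $\lambda-sb\ge m^2+\Delta$, so $\log(1-sb/\lambda)\ge-sb/(m^2+\Delta)$. Therefore, for $s\in[\Delta/2,\Delta]$,
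$$\mathcal L(\nu_s)-\mathcal L(\nu)\ge\frac{sn\Delta}{m^2+\Delta}\int b\ge\frac{n(v-u)}6\frac{\Delta^2}{(m+5\delta)^2}\ge4L.$$

*Lower bound.* Let $m=\sqrt{f_0(v)}-C_0\delta$. We may assume $m>20\delta$. Put $\Delta=5\delta m$ and suppose that $\sqrt{\lambda(u)}\le m-20\delta$, so that $\lambda(u)\le m^2-4\Delta$. Let $w$ be the last observation before $u$ with $\lambda(w)>m^2-2\Delta$. Then $I=[w,u)$ has $\nu(I)\ge2\Delta$. If there is no such observation, take $I=\emptyset$.

Now $\lambda$ is replaced by $\lambda+sb$, where $b$ is unimodal with values in $[0,1]$, vanishes off $[0,v]$, and equals $1$ on the first third of $[u,v]$. By (3), $\sum_ib(X_i)\ge m^2n\int b$. At observations with $b>0$ we have $\lambda+sb\le m^2-\Delta$, so $\log(1+sb/\lambda)\ge sb/(m^2-\Delta)$. Hence
$$\mathcal L(\nu_s)-\mathcal L(\nu)\ge\frac{sn\Delta}{m^2-\Delta}\int b\ge4L.$$

In each case there are at most $n+1$ possible intervals $I$. By Lemma 5, the two deviations have posterior probability at most $Cne^{-4L}/\alpha(J)\le Cn^{-3}$. This proves Theorem 1 with $\lambda$ in place of $f$, a version we also use below.

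Finally, $|\sqrt\lambda-\sqrt f|\le|T-1|\sqrt f$. We have $f(v)\le1/(v-u)$, and for the lower bound we may assume $f(u)\le f_0(v)\le1/(v-u)$. Now (2) completes the proof. ∎

## 3. Proof of Theorem 2

Write $\varepsilon=\varepsilon_n$ and $\bar h=\varepsilon^{1/s}$, so that $n\bar h\varepsilon^2=\log n$. For $x>0$, part (a) follows from Theorem 1 applied to $[x-\bar h,x]$ and $[x,x+\bar h]$.

At $x=0$, Theorem 1 on $[\bar h,2\bar h]$ gives
$$\lambda(0)\ge\lambda(\bar h)\ge z_0:=f_0(0)-C\varepsilon$$
with probability tending to one. For the upper bound, fix a small $\tau\in(0,1)$ and put $h=\tau\bar h$. We claim that
$$P(\nu(0,h)>2/n)\to0.\tag{4}$$
Theorem 1 on $[0,h]$, together with (4) and (2), then gives $f(0)\le f_0(0)+C\varepsilon$ with probability tending to one.

Let $y_1=n^{-2}$. With probability tending to one there is no observation in $(0,y_1)$, and then $\nu|_{(0,y_1)}$ keeps its prior law. Under that law,
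$$Ee^{-n\nu(0,y_1)}=\exp\Big(-\int_0^{y_1}\log(1+1/\theta)\,\alpha(d\theta)\Big)\to1.$$
Thus $\nu(0,y_1)=o_P(1/n)$.

It remains to show that $\Xi=\xi[y_1,h)$ is at most $n^{-3}$ with probability tending to one, because $\nu[y_1,h)\le\Xi/y_1$. Let $\lambda_1(y)=\nu([y,\infty)\cap[y_1,h))$, so that $\Xi=\int\lambda_1$. Theorem 1 with $u=0$ and dyadic $v$ gives, with probability tending to one,
$$\lambda(y)\le f_0(0)+C\sqrt{\frac{\log n}{ny}}+C\frac{\log n}{ny}\qquad(y_1\le y\le\bar h).$$
On the intersection of this event with $\{\lambda(\bar h)\ge z_0\}$, for large $n$,
$$\Xi\le\int_0^h(\lambda(y\vee y_1)-z_0)\,dy\le q_0:=C\sqrt\tau\,\bar h\varepsilon,$$
where $C$ does not depend on $\tau$.

Condition on $\nu$ outside $[y_1,h)$, with $\lambda(h)\ge z_0$. The posterior density of $\nu|_{[y_1,h)}$ relative to its prior is at most $\prod_i(1+\lambda_1(X_i)/z_0)$, because the normalizing constant is at least $1$. The expectation of this product over the data is at most $\exp\{n\Xi(1+C\varepsilon)\}$. Under the prior, $\Xi\sim\mathrm{Gamma}(\omega,n)$ with $\omega=\alpha[y_1,h)\le Ch$. By Fubini's theorem,
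$$P\big(n^{-3}<\Xi\le q_0,\ \lambda(h)\ge z_0\big)\le e^{Cn\varepsilon q_0}\frac{n^\omega}{\Gamma(\omega)}\int_{n^{-3}}^1q^{\omega-1}dq\le Cn^{C\sqrt\tau}\,\bar h\log n.$$
This tends to zero if $\tau$ is small enough, which proves (4) and part (a).

For (b), let $j^*$ be the largest $j$ with $f_0(j\bar h)\ge\varepsilon$. Then $j^*\le1/(\bar h\varepsilon)\le n$. For $j<j^*$, the middle third of $[j\bar h,(j+1)\bar h]$ has $\alpha$-mass at least $n^{-C}$. By Theorem 1 and a union bound, with probability tending to one, $|f(j\bar h)-f_0(j\bar h)|\le C\varepsilon$ for all $1\le j<j^*$. Part (a) covers $j=0$. Since $f_0((j^*-1)\bar h)\le C\varepsilon$, monotonicity and the Hölder condition extend the bound to all $y\ge0$. ∎

## 4. Reduction to a local Gaussian model

From now on assume (S), and let $n$ be large. Put
$$\beta=4\log n,\qquad h=h_n,\qquad\epsilon=|f_0'(x)|h,\qquad R=\lceil\beta^2\rceil,\qquad N=R^{10}.$$
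Then $nh\epsilon^2/f_0(x)=\beta$ and $\sigma_n=\epsilon/\sqrt\beta$.

The notation $\tilde O$ hides powers of $\log n$. An event holds *w.h.p.* if it fails with probability $O(n^{-c})$ for some $c>0$. By Markov's inequality, its conditional probability given any $\sigma$-field is then w.h.p. at least $1-n^{-c/2}$. An exceptional event of this kind contributes a negative power of $n$ to the expectation of any variable with second moment $\tilde O(1)$. We use both facts without further comment.

We write $\|\cdot\|_{BV}$ for the supremum norm plus the total variation. Integration by parts gives $|\int k\,dY|\le2\|k\|_{BV}\|Y\|_\infty$.

Let $\Omega$ be the set of nondecreasing step functions $\phi$ on $[-N,N]$, with jump locations $t_1<\dots<t_k$ and levels $y_0<\dots<y_k$, such that
$$y_0\in[-2N,-N/2],\qquad y_k\in[N/2,2N].$$
Write
$$g(t)=\phi(t)-t,\qquad s_j=y_j-y_{j-1},\qquad s_*=n^{-2}/\epsilon,\qquad\kappa(t)=h\,a(x+ht).$$
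Since $h\asymp\beta^{1/3}e^{-\beta/12}$,
$$e^{-\beta/12}\le\kappa(t)\le\beta e^{-\beta/12}\qquad(|t|\le N).\tag{5}$$

Let $\mathcal W=[w_-,w_+]=[x-Nh,x+Nh]$, and let $\mathcal O$ denote the observations outside $\mathcal W$. The local model has three ingredients: a Brownian motion $W$ on $[-N,N]$ with $W(-N)=0$, a number $\zeta$, and a finite nonzero measure $\Lambda$ for the pair $(y_0,y_k)$. Define
$$dV=dW+\Big(\zeta-\frac{W(N)}{2N}\Big)dt,\qquad H(\phi;W)=-\frac\beta2\int_{-N}^Ng^2+\sqrt\beta\int_{-N}^Ng\,dV,$$
and define a probability measure on $\Omega$ by
$$\mu_W(d\phi)=\frac{e^{H(\phi;W)}}{\mathcal Z(W)}\prod_{j=1}^k\frac{\kappa(t_j)1\{s_j\ge s_*\}}{s_j}\ \Lambda(dy_0,dy_k)\prod_{j=1}^kdt_j\prod_{j=1}^{k-1}dy_j.\tag{6}$$
The normalizing constant $\mathcal Z(W)$ includes the sum over $k\ge1$.

**Proposition 6.** One can choose $W$ independent of $\mathcal O$, and $\zeta,\Lambda$ depending only on $\mathcal O$, so that $E\zeta^2=O(1/N)$ and the following holds. Given $(X,W)$, a draw $f\sim\Pi(\cdot\mid X)$ and a draw $\phi\sim\mu_W$ can be coupled so that w.h.p.
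$$\sup_{|t|\le N}\Big|\frac{f(x+ht)-f_0(x+ht)}\epsilon+g(t)\Big|\le n^{-c}.\tag{7}$$
Moreover, for a fixed integer $M$, w.h.p.
$$\|g\|_\infty\le M,\qquad\min_js_j\ge2s_*,\qquad|\zeta|\le C\sqrt{\beta/N},\qquad\|W\|_\infty\le\sqrt{N\beta}.\tag{8}$$

*Proof. Localization.* Apply Theorem 1 to the intervals $[x+jh,x+(j+1)h]$ with $|j|\le N+1$, and use monotonicity. This gives $\sup_{\mathcal W}|\lambda-f_0|\le C\epsilon$ w.h.p.

*Small atoms.* Let $d$ be the total mass of the atoms of $\nu$ in $\mathcal W$ of size less than $2n^{-2}$. If $\lambda(w_+)\ge f_0(x)/2$, deleting any collection of these atoms divides $\prod_i\lambda(X_i)$ by a factor in $[1,e^{Cnd}]$. By (1), the prior expectation of $e^{Cnd}$ is at most
$$\exp\Big(\alpha(\mathcal W)\int_0^{2n^{-2}}(e^{Cns}-1)\frac{ds}s\Big)=1+O(1/n).$$
So, given the other atoms, their posterior law is within $O(1/n)$ of their prior law in total variation. It follows that w.h.p. $d\le1/n$ and no atom in $\mathcal W$ has size in $[n^{-2},2n^{-2})$.

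Let $\lambda^\circ$ be obtained by deleting the atoms in $\mathcal W$ of size less than $n^{-2}$. Define $\phi$ by
$$\lambda^\circ(x+ht)=f_0(x)-\epsilon\phi(t).$$
By the above, (2) and (S), w.h.p. this $\phi$ lies in $\Omega$ and satisfies (7) and the first two bounds in (8). It remains to compare its law with (6).

*Factorization.* On $\{\phi\in\Omega\}$, the posterior of $\lambda^\circ$ is proportional to its prior times $\prod_i\lambda^\circ(X_i)$, up to a factor $1+O(1/n)$. Let $\theta_j$ be the jump locations of $\lambda^\circ$ in $\mathcal W$, and let $z_0>\dots>z_k$ be its levels. Then
$$\sum_j\theta_j(z_{j-1}-z_j)=w_-z_0-w_+z_k+\int_{\mathcal W}\lambda^\circ.$$
The likelihood to the left of $\mathcal W$ depends only on $z_0$ and the atoms to the left. The likelihood to the right depends only on the atoms to the right, whose total mass is $z_k$.

Integrate out the outside atoms and use (1). The result is (6), with a measure $\Lambda$ determined by $\mathcal O$, and with $H$ replaced by
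$$\mathcal L_{\mathcal W}(\lambda^\circ)=\int_{\mathcal W}\log\lambda^\circ\,d\mathcal N-n\int_{\mathcal W}\lambda^\circ.$$
The measure $\Lambda$ is finite and nonzero, because the outside likelihood is positive and integrable and the prior law of $z_k$ has full support.

*Expansion.* Let $\lambda_*$ be the tangent line to $f_0$ at $x$, so that $\lambda^\circ-\lambda_*=-\epsilon g$ in the coordinate $t$. Uniformly on $\Omega$,
$$\|\log(\lambda^\circ/\lambda_*)+\epsilon g/f_0(x)\|_{BV}=\tilde O(h^2).$$
Also $f_0-\lambda_*=\tilde O(h^{1+\eta})$ on $\mathcal W$, and $nh^3\asymp\beta$. Taylor expansion gives
$$n\int_{\mathcal W}\big[f_0\log(\lambda^\circ/\lambda_*)-(\lambda^\circ-\lambda_*)\big]=-\frac\beta2\int g^2+\tilde O(h^\eta).$$
Put $V_n(t)=-(nhf_0(x))^{-1/2}(\mathcal N-nF_0)[w_-,x+ht]$. Then
$$\mathcal L_{\mathcal W}(\lambda^\circ)-\mathcal L_{\mathcal W}(\lambda_*)=-\frac\beta2\int g^2+\sqrt\beta\int g\,dV_n+\tilde O(h^\eta+h\|V_n\|_\infty).\tag{9}$$

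*Gaussian approximation.* Put $\zeta=V_n(N)/(2N)$. It is determined by the count $m=\mathcal N(\mathcal W)$, and hence by $\mathcal O$. The bounds on $\zeta$ follow from the binomial law of $m$. In particular $m=2Nnhf_0(x)(1+\tilde O(h))$ w.h.p.

Given $\mathcal O$, the $m$ observations in $\mathcal W$ are i.i.d. In the coordinate $t$, their distribution function is $(t+N)/(2N)+\tilde O(h)$. Apply the strong approximation conditionally on $\mathcal O$, and use the Brownian modulus of continuity. We obtain a Brownian bridge $\mathbb B$, independent of $\mathcal O$, such that w.h.p.
$$\sup_t\Big|V_n(t)-\sqrt{2N}\,\mathbb B\Big(\frac{t+N}{2N}\Big)-\zeta(t+N)\Big|=\tilde O(h^{1/2}).$$
Complete the rescaled bridge to a Brownian motion $W$, using an independent Gaussian endpoint. Then $\|V_n-V\|_\infty=\tilde O(h^{1/2})$ w.h.p., and the bound on $W$ in (8) is a Gaussian tail bound.

Since $\|g\|_{BV}\le CN$ on $\Omega$, the right side of (9) is w.h.p. $H(\phi;W)+O(n^{-c})$, uniformly on $\Omega$. The posterior law of $\phi$ is therefore w.h.p. within $O(n^{-c})$ of $\mu_W$ in total variation. This gives the coupling. ∎

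In Sections 5–8, $\phi$ and $\phi'$ are conditionally independent draws from $\mu_W$. Primes on path quantities refer to the second draw.

## 5. Draws are regular staircases

Let $r=r_n$ be integers with $R\le r\le N$. A *step* is a maximal interval $I\subset[-r,r]$ on which $\phi$ is constant. Denote its length, midpoint and level by $\ell_I$, $c_I$ and $y_I$. Define
$$Q_r=\sum_I\Big[\frac{(\ell_I-1)^2(\ell_I+2)}{24}+\frac{\ell_I(y_I-c_I)^2}2\Big].$$
We have $\int_Ig^2=\ell_I^3/12+\ell_I(y_I-c_I)^2$ and $(\ell-1)^2(\ell+2)=\ell^3-3\ell+2$. So if $\phi$ has $k$ jumps in $(-r,r)$, then
$$\frac12\int_{-r}^rg^2+\frac{k+1}{12}=\frac r4+Q_r.\tag{10}$$
A step shorter than $1/2$ contributes at least $1/48$ to $Q_r$. Hence
$$k+1\le4r+48Q_r.\tag{11}$$
Call a step *$\delta$-regular* if $|\ell_I-1|\le\delta$ and $|y_I-c_I|\le\delta$. For fixed $\delta\in(0,1/2]$,
$$\sum_{I\text{ not }\delta\text{-regular}}(1+\ell_I)\le C_\delta Q_r.\tag{12}$$

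**Lemma 7.** There is a deterministic sequence $\rho\to0$, with $\rho\ge\beta^{-1/4}$, such that w.h.p. every nondecreasing step function with $|g|\le2M+2$ on $[-r,r]$ satisfies
$$\Big|\int_{-r}^rg\,dW\Big|+\Big|\int_{-r}^rg\,dV\Big|\le\rho r+C\beta^{1/4}Q_r.$$

*Proof.* Let $\mathcal C$ be the class of these functions $g$, and let $\mathcal C_0$ be the subclass with $Q_r\le r\beta^{-1/4}$. Write $\mathcal H(\cdot,s)$ for the logarithm of the covering number in $L^2[-r,r]$ at radius $s\sqrt{2r}$. The entropy bound for monotone functions, applied on each unit interval, gives $\mathcal H(\mathcal C,s)\le Cr/s$.

We claim that $\mathcal H(\mathcal C_0,s)=o(r)$ for each fixed $s$. Cut $[-r,r]$ into blocks of a fixed integer length $D$, plus a shorter remainder. Fix $\delta$. By (12), uniformly on $\mathcal C_0$, all but $o(r)$ blocks meet only $\delta$-regular steps. If $\delta=\delta(s,D)$ is small, then on each such block $g$ is within root mean square distance $s/4$ of a translate of the sawtooth $\lfloor t\rfloor+\frac12-t$.

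These translates have an $s/4$-net of size at most $1+C/s^2$, whatever the value of $D$. The remaining blocks contribute $o(r)$ to the squared distance. Hence
$$\limsup_n\mathcal H(\mathcal C_0,s)/r\le(2/D)\log(1+C/s^2).$$
Letting $D\to\infty$ proves the claim.

Dudley's bound gives
$$E\sup_{\mathcal C}\Big|\int g\,dW\Big|\le C\sqrt r+C\sqrt r\int_0^C\sqrt{\mathcal H(\mathcal C,s)}\,ds=O(r).$$
For $\mathcal C_0$ the same bound is $o(r)$, by dominated convergence. All variances are $O(r)$, so each supremum exceeds its mean by $r\beta^{-1/4}$ with probability at most $2e^{-c\beta^{3/2}}$.

Outside $\mathcal C_0$ we have $r\le\beta^{1/4}Q_r$. Finally, by (8), replacing $W$ by $V$ changes the integrals by $O(r\sqrt{\beta/N})$. ∎

**Lemma 8.** W.h.p., $Q_r\le6\rho r/\sqrt\beta$. In particular, w.h.p. $Q_r$ is bounded by a deterministic sequence that is $o(r/\sqrt\beta)$.

*Proof.* Work on the event of Lemma 7. Condition on $\phi$ outside $(-r,r)$, with $|g(\pm r)|\le M$. The conditional law has the form (6) on $[-r,r]$, with fixed end levels. We compare unnormalized weights.

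*Lower bound on the total weight.* Consider paths with one jump within $1/\beta$ of each integer $j$ with $|j|\le r-M-1$, and no other jumps. Let each intermediate level lie within $1/\beta$ of the half-integer between the corresponding integers. These paths have $|g|\le2M+2$ and $Q_r\le C+Cr/\beta^2$, and their jump sizes lie between two positive constants. Their coordinates fill a volume of at least $\beta^{-4r}$. By (5), (10) and Lemma 7, and since $\beta\le r$, the total weight is at least
$$\exp\{-\beta r/4-\sqrt\beta\rho r-Cr\log\beta\}.$$

*Upper bound on the weight of bad paths.* Without the factor $e^H$, the paths with $k$ jumps have mass at most
$$\frac{(2r\beta e^{-\beta/12})^k}{k!}\,s_*^{-1}\big(\log(4N/s_*)\big)^{k-1}\le e^{3r}\beta^{2k}e^{-\beta k/12}.$$
By (11), $\beta^{2k}\le\beta^{-k}\exp\{(12r+144Q_r)\log\beta\}$. Now apply (10) and Lemma 7. The terms $144Q_r\log\beta$ and $C\beta^{3/4}Q_r$ together are at most $\beta Q_r/2$. So the paths with $k$ jumps, $|g|\le M$ and $Q_r>6\rho r/\sqrt\beta$ have weight at most
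$$\beta^{-k}\exp\{-\beta r/4-2\sqrt\beta\rho r+Cr\log\beta\}.$$

Sum over $k$ and divide by the lower bound. Since $\sqrt\beta\rho\ge\beta^{1/4}$, the ratio is at most $e^{-r}$. Together with (8), this proves the lemma. ∎

## 6. Two draws share the same staircase

In this section and the next, $r=R$. Let
$$\mathcal D=\{t\in[-R,R]:|\phi(t)-\phi'(t)|>1/10\}.$$

**Lemma 9.** $E|\mathcal D|=o(R/\sqrt\beta)$.

*Proof.* Let $\bar g$ be the average of $g$ over $[-R,R]$, and put $k_\phi=(g-\bar g)1_{[-R,R]}$.

For a fixed function $k$ of integral zero, adding $sk\,dt$ to $dW$ leaves $W(N)$ unchanged and adds $s\sqrt\beta\int kg$ to $H$. Let $p(\phi;W)$ be the density in (6). Gaussian integration by parts (the derivative of the Cameron–Martin formula at $s=0$) gives, for each fixed path $\phi$,
$$E\Big[p(\phi;W)\int k\,dW\,\Big|\,\mathcal O\Big]=\sqrt\beta\,E\Big[p(\phi;W)\int\langle k,g-g'\rangle\,\mu_W(d\phi')\,\Big|\,\mathcal O\Big].$$
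Differentiation is justified because $|g|\le3N$ on $\Omega$. Take $k=k_\phi$ and integrate over $\phi$. Using the symmetry of the two draws,
$$E\int k_\phi\,dW=\sqrt\beta\,E\langle k_\phi,k_\phi-k_{\phi'}\rangle=\frac{\sqrt\beta}2E\|k_\phi-k_{\phi'}\|_2^2.$$

The left side is $o(R)$. This follows from Lemmas 7 and 8, together with the w.h.p. bound $|\bar g|\,|W(R)-W(-R)|\le M\sqrt{R\beta}$. Hence $E\|k_\phi-k_{\phi'}\|_2^2=o(R/\sqrt\beta)$.

Finally, $\bar g=(2R)^{-1}\sum_I\ell_I(y_I-c_I)$, so $\bar g^2\le Q_R/R$. Thus w.h.p. $|\bar g-\bar g'|\le1/20$, and then $|\mathcal D|\le400\|k_\phi-k_{\phi'}\|_2^2$. ∎

Call a step $I$ of $\phi$ *matched* if the following three conditions hold:

* $I\not\subset\mathcal D$;
* $I$ is at distance more than $5$ from $\pm R$;
* all steps of $\phi$ and $\phi'$ within distance $3$ of $I$ are $0.01$-regular.

For a matched $I$, let $I'$ be a step of $\phi'$ that meets $I\setminus\mathcal D$. Then $|y_I-y_{I'}|\le0.1$, while the levels of adjacent $0.01$-regular steps differ by an amount in $[0.97,1.03]$. Hence $I\triangle I'\subset\mathcal D$. It follows that $I'$ is unique, that $I\mapsto I'$ is injective, and that $\sum|I\triangle I'|\le2|\mathcal D|$. By (12) and Lemmas 8 and 9,
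$$E\sum_{I\text{ unmatched}}\ell_I+E\sum_{I\text{ matched}}|I\triangle I'|=o(R/\sqrt\beta).\tag{13}$$

## 7. The posterior at a random location

Let $\pi_t(y)=\pi_t(y;W)=\mu_W(g(t)\le y)$. Let $U$ be uniform on $[-R,R]$ and independent of everything else, and let $\hat m$ be the median of $\pi_U$.

**Proposition 10.**

(i) $\sup_y|\pi_U(y)-\Phi(\sqrt\beta(y-\hat m))|\to0$ in probability.

(ii) $\hat m\Rightarrow\mathrm{Unif}[-\frac12,\frac12]$.

(iii) If $\chi\ge0$ is Lipschitz on $[0,1]$ and $\chi(0)=\chi(1)=0$, then
$$\sqrt\beta\,E\chi(\pi_U(0))\to\int_{\mathbb R}\chi(\Phi(z))\,dz.$$

*Proof. The conditional law of one level.* For a step $I$ not touching $\pm R$, write $V(I)=\int_IdV$ and put
$$\hat y_I=c_I+\frac{V(I)}{\sqrt\beta\,\ell_I},\qquad Z_I=\sqrt\beta(y_I-\hat y_I).$$
Let $y_-$ and $y_+$ be the adjacent levels. By (6), given all other coordinates, $y_I$ has density proportional to
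$$\frac{\exp\{-\beta\ell_I(y-\hat y_I)^2/2\}}{(y-y_-)(y_+-y)},\qquad y_-+s_*\le y\le y_+-s_*.$$

Call $I$ *admissible* if $\ell_I$, $\hat y_I-y_-$ and $y_+-\hat y_I$ all lie in $[1/2,2]$. This condition does not involve $y_I$. For admissible $I$ and $|y-\hat y_I|\le1/4$, the denominator is constant up to a factor $1+O(|y-\hat y_I|)$. The rest of the range has relative weight at most $C\sqrt\beta e^{-\beta/64}\log(1/s_*)$. Therefore:

$(\ast)$ Uniformly over admissible steps, the conditional law of $Z_I$ is within $o(1)$ of the normal law with mean $0$ and variance $1/\ell_I$ in total variation, and has a bounded second moment.

Let $\mathcal V$ be the event that $|V(K)|\le\sqrt\beta/100$ for all intervals $K\subset[-R,R]$ of length at most $2$. It holds w.h.p. On $\mathcal V$, every matched step $I$ and its partner $I'$ are admissible.

*Proof of (i) and (ii).* Let $I$ be the step of $\phi$ containing $U$. By (13), with probability tending to one, $I$ is matched and $U\in I'$. By (12), Lemma 8 and (13),
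$$\ell_I\to1,\qquad\sqrt\beta\,|I\triangle I'|\to0\qquad\text{in probability}.$$
On $[-3,3]$, the process $V(U+\cdot)-V(U)$ is a Brownian motion plus an $o_P(1)$ drift. Its modulus of continuity gives $V(I)/\ell_I-V(I')/\ell_{I'}=o_P(1)$. Since $|c_I-c_{I'}|\le|I\triangle I'|$, we conclude that $\sqrt\beta(\hat y_I-\hat y_{I'})=o_P(1)$.

Let $\mathcal T=\{U\}\cup[c_I-\frac14,c_I+\frac14]$. With probability tending to one, $\mathcal T\subset I'$, and then on $\mathcal T$
$$\phi'=\hat y_I+(Z_{I'}+o_P(1))/\sqrt\beta.$$
Apply $(\ast)$ to the step of $\phi'$ containing $U$, and average over $\phi'$ given $(\mathcal O,W,U,\phi)$. This yields
$$\sup_{t\in\mathcal T}\sup_y\big|\pi_t(y)-\Phi(\sqrt\beta(t+y-\hat y_I))\big|\to0\quad\text{in probability}.\tag{14}$$
Taking $t=U$ gives $\hat m=\hat y_I-U+o_P(\beta^{-1/2})$, and hence (i).

It also gives $\hat m=c_I-U+o_P(1)$. Given $I$, the point $U$ is uniform on $I$, and $\ell_I\to1$. This proves (ii).

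*Proof of (iii).* Fix $K>0$, and write
$$\sqrt\beta\,E\chi(\pi_U(0))=\frac{\sqrt\beta}{2R}E\int_{-R}^R\chi(\pi_t(0))\,dt=T_1+T_2,$$
where $T_1$ comes from the set $\{t:|g(t)|\le K/\sqrt\beta\}$ and $T_2$ from its complement.

By (13), unmatched steps contribute $o(1)$ to $T_1$. On a matched step $I$, the relevant points are $t=y_I+z/\sqrt\beta$ with $|z|\le K$. So, with $I$ again the step containing $U$,
$$T_1=E\Big[\frac{1\{I\text{ matched}\}}{\ell_I}\int_{-K}^K\chi\big(\pi_{y_I+z/\sqrt\beta}(0)\big)\,dz\Big]+o(1).$$
By (14), $(\ast)$ and bounded convergence,
$$T_1\to E\int_{-K}^K\chi(\Phi(Z+z))\,dz,$$
where $Z$ is standard normal. As $K\to\infty$, this tends to $\int\chi(\Phi(z))\,dz$.

It remains to show that $T_2\le C/K+o(1)$. Since $\chi(p)\le C\min(p,1-p)$, for every $\phi$ we have
$$\chi(\pi_t(0))\le C\mu_W\{\phi':g(t)g'(t)\le0\}.$$
If $g(t)g'(t)\le0$, then $|g(t)|\le|\phi(t)-\phi'(t)|$. Hence
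$$T_2\le\frac{C\sqrt\beta}R\,E\big|\{t\in[-R,R]:K/\sqrt\beta<|g(t)|\le|\phi(t)-\phi'(t)|\}\big|.$$
By (13), we may discard the unmatched steps and the sets $I\setminus I'$, as well as the event $\mathcal V^c$, at a cost of $o(1)$. On $I\cap I'$, the function $g$ has slope $-1$ and $\phi-\phi'$ is constant. With $D_I=\sqrt\beta|y_I-y_{I'}|$, this gives
$$T_2\le\frac CR\,E\Big[1_{\mathcal V}\sum_{I\text{ matched}}D_I1\{D_I>K\}\Big]+o(1).$$

Now $D_I\le A_I+B_I$, where
$$A_I=|Z_I|+|Z_{I'}|+2|V(I)|+2|V(I')|,\qquad B_I=\sqrt\beta\,|I\triangle I'|.$$
Considering separately $A_I\ge B_I$ and $A_I<B_I$ gives
$$D_I1\{D_I>K\}\le4A_I^2/K+2B_I.$$
By (13), $E\sum B_I=o(R)$.

Each draw has at most $4R$ admissible steps, so by $(\ast)$ the expected sum of $Z_I^2$ over them is $O(R)$. The sum of $V(I)^2$ over admissible steps is at most a constant times the sum of the squared oscillations of $V$ over the unit intervals of $[-R,R]$. That sum also has mean $O(R)$. Hence $E[1_{\mathcal V}\sum A_I^2]\le CR$, and $T_2\le C/K+o(1)$. ∎

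## 8. From a random location to a fixed location

**Proposition 11.** For each $|u|\le R$ there is a Brownian motion $W^u$, which is a function of $W$, such that
$$E\sup_y|\pi_0(y;W)-\pi_u(y;W^u)|\le C\beta^{-5/2}.$$
The constant does not depend on $u$.

*Proof. The deformation.* Fix a smooth function $\psi$ that equals $1$ on $[-\frac14,\frac14]$ and is supported in $(-\frac12,\frac12)$. Put
$$\tau_u(t)=t+u\psi(t/N),\qquad v(t)=\frac{d}{dt}\psi(t/N).$$
Then $\tau_u$ is an increasing diffeomorphism with derivative $1+uv\ge1/2$, and it is the identity outside $(-N/2,N/2)$. Define
$$\phi^u=\tau_u\circ\phi\circ\tau_u^{-1},\qquad W^u(\tau_u(t))=\int_{-N}^t\sqrt{1+uv}\,dW.$$
The process $W^u$ is a Brownian motion independent of $\mathcal O$.

The map $\phi\mapsto\phi^u$ is a bijection of $\Omega$. It applies $\tau_u$ to every jump location and every level, and it fixes $y_0$ and $y_k$. Let $p_u$ be the density of the pullback of $\mu_{W^u}$ under this map, relative to $\Lambda(dy_0,dy_k)\prod dt_j\prod dy_j$. Then $p_0$ is the density of $\mu_W$. Write $p_u=e^{S(u)}/\mathcal Z(W^u)$.

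Let $\mathcal G$ be the set of paths with $\|g\|_\infty\le M$, $k\le5N$ and $\min_js_j\ge2s_*$. By (8), (11) and Lemma 8 with $r=N$, we have $\phi\in\mathcal G$ w.h.p. On $\mathcal G$, the indicators in (6) equal one for every $\phi^u$, and
$$\begin{aligned}S(u)={}&H(\phi^u;W^u)+\sum_{j=1}^k\log\kappa(\tau_u(t_j))-\sum_{j=1}^k\log\big(\tau_u(y_j)-\tau_u(y_{j-1})\big)\\&+\sum_{j=1}^k\log(1+uv(t_j))+\sum_{j=1}^{k-1}\log(1+uv(y_j)).\end{aligned}$$

*A second-order estimate.* We claim that if $\phi\in\mathcal G$ and $W,\zeta$ satisfy (8), then
$$|S(u)+S(-u)-2S(0)|\le C\beta^{-5}.\tag{15}$$
By (S), the sum involving $\kappa$ varies with $u$ by $\tilde O(h^\eta)$. In the other three sums, each term is a constant plus $\pm\log(1+ub)$ for some $|b|\le C/N$. Their total contribution to the second difference is $O(R^2/N)$.

To treat $H$, put $\omega(t)=\psi(\phi(t)/N)-\psi(t/N)$. Then $\phi^u(\tau_u(t))-\tau_u(t)=g(t)+u\omega(t)$. A change of variables gives
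$$H(\phi^u;W^u)=-\frac\beta2\int(g+u\omega)^2(1+uv)\,dt+\sqrt\beta\int(g+u\omega)\sqrt{1+uv}\,dW+\sqrt\beta\,b_1(u)b_2(u),$$
where
$$b_1(u)=\zeta-\frac1{2N}\int\sqrt{1+uv}\,dW,\qquad b_2(u)=\int(g+u\omega)(1+uv)\,dt.$$
Since $\phi$ is monotone and $|g|\le M$,
$$\|g\|_{BV}\le CN,\qquad\|\omega\|_\infty\le C/N,\qquad\|\omega\|_{BV}\le C,\qquad\|v\|_{BV}\le C/N.$$
For $|u|\le R$, the second derivatives in $u$ of the three terms are bounded as follows.

* For the first term, the second derivative is $O(\beta/N)$.
* For the second term, the twice differentiated integrand is $\omega v(1+uv)^{-1/2}-\frac14(g+u\omega)v^2(1+uv)^{-3/2}$. Its $BV$ norm is $O(1/N)$, so the second derivative is $O(\sqrt\beta\|W\|_\infty/N)=O(\beta/\sqrt N)$.
* For the third term, the $i$th derivatives of $b_1$ and $b_2$ are $O(N^{-i})$ and $O(N^{1-i})$ for $i=0,1,2$. The second derivative is therefore $O(\sqrt\beta/N)$.

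The second difference of $H$ is thus $O(R^2\beta/\sqrt N)=O(\beta^{-5})$. This proves (15).

*The normalizing constants.* Put
$$D=\log\mathcal Z(W)-\tfrac12\log\mathcal Z(W^u)-\tfrac12\log\mathcal Z(W^{-u}).$$
We have $|\log\mathcal Z(W)-\log\mathcal Z(0)|\le C\sqrt\beta N\|W\|_\infty$, so $ED^2=\tilde O(1)$. Given $\mathcal O$, the three Brownian motions have the same law. Hence $ED=0$.

By (15), w.h.p.
$$\tfrac12(p_u+p_{-u})\ge\sqrt{p_up_{-u}}\ge e^{D-C\beta^{-5}}p_01_{\mathcal G}.\tag{16}$$
Integrating over paths gives $D\le C\beta^{-5}-\log\mu_W(\mathcal G)$. Thus $D\le C\beta^{-5}$ w.h.p., and $E|D|=2ED_+=O(\beta^{-5})$.

*Conclusion.* Let $\Delta=|D|+C\beta^{-5}+\mu_W(\mathcal G^c)$, so that $E\Delta=O(\beta^{-5})$. Inequality (16) implies
$$\int\sqrt{p_up_{-u}}\ge1-\Delta,\qquad\int\min\{p_0,\tfrac12(p_u+p_{-u})\}\ge1-\Delta.$$
The first bound gives $\|p_u-p_{-u}\|_1\le2\sqrt{2\Delta}$. The second gives $\|p_0-\frac12(p_u+p_{-u})\|_1\le2\Delta$. Therefore $E\|p_u-p_0\|_1=O(\beta^{-5/2})$.

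Finally, $\phi^u(u)=\tau_u(\phi(0))$, and $\tau_u(y)=y+u$ for $|y|\le N/4$. For these $y$, the $p_u$-probability of $\{g(0)\le y\}$ is exactly $\pi_u(y;W^u)$. The remaining $y$ are covered by monotonicity, since $|g(0)|\le M$ w.h.p. ∎

## 9. Proofs of Theorem 3 and Corollary 4

The triple $(\mathcal O,W^U,U)$ has the same law as $(\mathcal O,W,U)$. By Proposition 11, all three statements of Proposition 10 therefore hold for $\pi_0$ and its median. In statement (iii) the error is $O(\sqrt\beta\cdot\beta^{-5/2})$.

**Parts (a) and (b).** By (7), w.h.p.
$$f(x)=f_0(x)-\epsilon g(0)+O(\epsilon n^{-c}),$$
and $\epsilon=\sigma_n\sqrt\beta=2\sigma_n\sqrt{\log n}$. Statements (i) and (ii) for $\pi_0$ now give (a), and give (b) for the median and for a draw.

For the posterior mean, note that $(f(x)-f_0(x))/\epsilon$ is uniformly integrable, by Theorem 1 and the bound $f(x)\le1/x$. By (a), two independent posterior draws differ at $x$ by $o_P(\epsilon)$, and hence by $o(\epsilon)$ in mean. By Jensen's inequality, a draw and the posterior mean also differ by $o(\epsilon)$ in mean.

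**Part (c).** The function $g$ has slope $-1$ on each step, and w.h.p. there are at most $5R$ steps in $[-R,R]$. So $P(|g(U)|\le n^{-c})$ is bounded by a negative power of $n$. By Proposition 11, $P(|g(0)|\le n^{-c})=O(\beta^{-5/2})$.

Put $P_1=\Pi(f(x)\ge f_0(x)\mid X)$ and $P_2=\Pi(f(x)>f_0(x)\mid X)$. The last bound and (7) give
$$E|P_i-\pi_0(0)|=O(\beta^{-5/2}),\qquad i=1,2.$$
Coverage implies $P_1\ge\gamma/2$ and $P_2\le1-\gamma/2$. Conversely, coverage holds if both $P_i$ lie in $(\gamma/2,1-\gamma/2)$.

By Markov's inequality, for each fixed $\delta>0$ we have $P(|P_i-\pi_0(0)|>\delta)=o(\beta^{-1/2})$. Approximate the indicator of $[\gamma/2,1-\gamma/2]$ from above and below by Lipschitz functions, and apply statement (iii) for $\pi_0$. This gives
$$\sqrt\beta\,P(f_0(x)\in\mathcal I_n)\to\big|\{z:\gamma/2\le\Phi(z)\le1-\gamma/2\}\big|=2z_\gamma.$$
Since $\sqrt\beta=2\sqrt{\log n}$, this is (c).

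**Part (d).** By (a), $|\mathcal I_n|/(2z_\gamma\sigma_n)\to1$ in probability. Now apply (b). ∎

**Proof of Corollary 4.** Let $\varepsilon_n=(\log n/n)^{1/3}$ and $w=\beta^3\varepsilon_n$. Extend $f$ and $f_0$ by zero to the negative axis, and put
$$Y_n(x)=\frac1{2w\varepsilon_n}\int_{x-w}^{x+w}|f-f_0|.$$
Fix $x$ satisfying (S), and take $r=\lceil w/h\rceil\asymp\beta^3$. By (8), (12) and Lemma 8, $(2r)^{-1}\int_{-r}^r|g|\to1/4$ in probability. By (7),
$$Y_n(x)\to\tfrac14|4f_0(x)f_0'(x)|^{1/3}\quad\text{in probability}.$$

By Theorem 2(b), with probability tending to one we have $\sup_xY_n(x)\le C$ and
$$\int_0^BY_n=\varepsilon_n^{-1}\int_0^B|f-f_0|+O(w).$$
Fubini's theorem and bounded convergence complete the proof. ∎
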